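\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\fg}{\mathfrak g}
\newcommand{\x}{\mathbf x}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sd}{\mathsf d}
\newcommand{\ini}{\mathrm{in}}
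\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title[Nonlinear waves are controllable in uniform time]{Yang--Mills and defocusing waves are controllable in uniform time:\\ Zero modes and memory as controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two smooth Cauchy data on a ball for the Yang--Mills equations, with compact semisimple group, are shown to be joined by a solution in a time that depends only on the radius. The same holds for finite-energy data of the defocusing equation $\Box\phi+\phi^p=0$, with $p$ odd, in at most three space dimensions and up to the energy-critical power. For the cubic equation every time larger than the diameter suffices, and this threshold is optimal. For these nonlinearities, this answers the question of Dehman, Lebeau and Zuazua whether the control time must grow with the size of the data. The proof starts from the description of Yang--Mills fields on a null cylinder given by Riello and Schiavina, and uses the boundary data of that description as controls. In a first stage, we show that they steer any state arbitrarily close to any other within an arbitrarily thin null slab. A second stage removes the remaining error.
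\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Omega\subset\R^n$ be the ball of radius $R$. A wave equation is \emph{exactly controllable} on $\Omega$ in time $T$ if any two Cauchy data on $\Omega$ are the initial and final data of a solution on $[0,T]\times\Omega$. No boundary condition is imposed, since the boundary values of the solution are the control. The linear wave equation has this property for $T>2R$ \cite{Rus,Lio}.

For subcritical defocusing equations, the model being
\begin{equation}\label{e:nlw}
\Box\phi+\phi^p=0,\qquad \Box=\p_t^2-\Delta_\x,
\end{equation}
Dehman, Lebeau and Zuazua \cite{DLZ} proved that any two finite-energy data can be joined. They first damp the solution until it is small, so their control time depends on the size of the data. They left open whether one time works for all data (see also \cite{Zua07}). We show that it does for \eqref{e:nlw}, and we prove the same for the Yang--Mills equations (YM).

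Our starting point is the work of Riello and Schiavina \cite{RS} on YM on a null cylinder $I\times S$. There, dressing by the Wilson lines along the generators removes the null component of the connection, and the Gauss constraint becomes a transport equation. What remains is a free spatial connection $a$ and the electric flux $e$ through one end. For a semisimple group the fluxes through the two ends are independent. Their difference, the memory, contains a commutator of the oscillating modes of $a$.

In \cite{RS} the boundary fluxes label superselection sectors of a single cylinder. We let the cylinder move through a family of parallel null planes, and use the data at one of its ends as controls. The argument has two stages.
\begin{enumerate}
\item The boundary data shift the \emph{zero mode} of $a$, its part which is constant along the generators, as fast as we wish. Through the memory, they also shift $e$. The nonlinearity converts these shifts into shifts by all polynomials along the generators. Hence a thin null slab turns any state into almost any other (Theorem \ref{t:slab}).
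\item The remaining error is removed by perturbing a linear control problem.
\end{enumerate}
The scalar equation has the same structure, without the flux.

\subsection{Specifics}
We prove exact controllability in three situations.
\begin{enumerate}
\item YM in $1+3$ dimensions, with compact semisimple group, for $T>8R$. The data are smooth and the solution is $C^k$, for any prescribed $k$ (Theorem \ref{t:YM}).
\item Equation \eqref{e:nlw} in the energy space, for $T>12R$. Here $p\ge3$ is any odd integer if $n=1,2$, and $p=3,5$ if $n=3$ (Theorem \ref{t:nlw}).
\item The cubic equation in the energy space, for $n\le3$ and $T>2R$ (Theorem \ref{t:nlw}). The statement is false for $T<2R$.
\end{enumerate}
There is no restriction on the size of the data. Corollary \ref{c:internal} gives the version with a control force supported outside the ball, which is the setting of \cite{DLZ}.

We do not claim that $8R$ and $12R$ are optimal. We do not treat non-polynomial nonlinearities or control from part of the boundary, and we give no bound on the size of the control.

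\subsection{A note on earlier work}
Controllability in uniform time was known for nonlinearities of nearly linear growth \cite{Zua93}, and for large data with small low-frequency part \cite{DL}. The large-data results \cite{DLZ,Lau,JL} cover more general nonlinearities or geometries than ours, in a time that depends on the data. We know of no earlier large-data controllability result for YM.

Several of our tools are borrowed. Generating new directions from the leading term of a nonlinearity is the saturation method of Jurdjevic--Kupka \cite{JK} and Agrachev--Sarychev \cite{AS}; see also \cite{Shi}. We use it in the rescaled form of \cite{GHM}. Steering along large excursions is in the spirit of Coron's return method \cite{Cor}. The use of extensions and of Huygens' principle in the second stage goes back to Russell \cite{Rus}. The characteristic initial value problem is classical \cite{Ren,Luk,CCW}, but we need a quantitative version and prove it.

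Oscillating null data are also used to change charges in characteristic gluing for the Einstein equations \cite{CR,Cz}; see \cite{ACR,KU} for that problem. There one joins two cuts \emph{along} a null hypersurface. We join two solutions \emph{across} a null slab. The new point is that saturation applies to the evolution in null time, where the control acts only at one end of the generators.

\subsection{Structure of the paper}
Section \ref{s:frame} collects the facts we cite on the Cauchy problem. Section \ref{s:setup} writes both equations as control systems in null time. Section \ref{s:first} contains the first stage. Sections \ref{s:YM} and \ref{s:nlw} contain the second stage for YM and for \eqref{e:nlw}, and are independent of each other. Two estimates are proved in Appendix \ref{a:proofs}.

\section{Theoretical framework}\label{s:frame}

\begin{assumption}
In the \emph{scalar case}, $n\in\{1,2,3\}$ and $p\ge3$ is odd, with $p\le5$ if $n=3$. In the \emph{YM case}, $n=3$, the group $G$ is compact, connected and semisimple with Lie algebra $\fg$, and we set $p=3$.
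\end{assumption}

We write $Z_T=[0,T]\times\overline\Omega$, $\phi[t]=(\phi(t),\p_t\phi(t))$ and
\[
\cH=H^1(\R^n)\times L^2(\R^n),\qquad \cH_\Omega=H^1(\Omega)\times L^2(\Omega).
\]
We denote by $\mathcal E:\cH_\Omega\to\cH$ a bounded extension operator. Its values are supported in $\{|\x|\le R+\eta\}$, where $\eta\in(0,1)$ is fixed as small as needed.

\subsection{The scalar equation}
On a bounded time interval,
\begin{equation}\label{e:stri}
\sup_t\|w[t]\|_\cH+\|w\|_{L^p_tL^{2p}}\le C\big(\|w[0]\|_\cH+\|\Box w\|_{L^1_tL^2}\big).
\end{equation}
This is a Strichartz estimate if $(n,p)=(3,5)$, and follows from Sobolev's inequality otherwise. Every datum in $\cH$ has a unique global solution of \eqref{e:nlw} in this class. Propagation has speed at most one, and data in $C_c^\infty$ give smooth solutions \cite{Jor,Gri,SS94,SS98}.

Let $p'=p/(p-1)$. By \eqref{e:stri}, H\"older's inequality and a subdivision of the time interval, $\Box+V$ is well posed in the same class for $V\in L^{p'}_tL^{2p'}$. The map $\phi\mapsto\phi^p$ is a bounded polynomial from $L^p_tL^{2p}$ to $L^1_tL^2$. So, by the implicit function theorem, solutions of \eqref{e:nlw} depend smoothly on their data and on a small source term.

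\subsection{The Yang--Mills equations}
The equations are $D^\mu F_{\mu\nu}=0$. A connection $A$ induces the Cauchy data $(\bA,\bE)=(A_i,F_{0i})$. A \emph{YM datum} is a pair satisfying the Gauss constraint $\Div_\bA\bE=0$. In the temporal gauge $A_0=0$, with $\bB$ the magnetic field of $\bA$, the remaining equations are
\begin{equation}\label{e:temporal}
\p_t\bA=\bE,\qquad \p_t\bE=-\curl_\bA\bB,\qquad \p_t\bB=\curl_\bA\bE.
\end{equation}
By Eardley and Moncrief \cite{EM}, a YM datum on $\R^3$ that lies in every $H^s$ has a global smooth solution.

\begin{lemma}[Extension]\label{l:ext}
In both cases, every smooth datum on $\overline\Omega$ is induced at $t=0$ by a smooth solution on $\R^{1+n}$.
\end{lemma}
\begin{proof}
Extend the datum smoothly with compact support. This suffices in the scalar case. In the YM case, replace $\bE$ by $\bE-\varphi\,\p_r$, where $r^{-2}D_r(r^2\varphi)=\Div_\bA\bE$ and $\varphi=0$ for $r\le R$. The Gauss constraint now holds everywhere. For large $r$, $\varphi$ is $r^{-2}$ times a function of the angles, so the datum lies in every $H^s$.
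\end{proof}

\section{Fields on a null slab: geometric setup}\label{s:setup}

\subsection{The null phase space}
Write $\x=(x,x^n)$ and
\[
u=t-x^n,\qquad v=\tfrac12(t+x^n).
\]
The metric is $-2\,du\,dv+dx^2$, and $\Box=2\p_u\p_v-\Delta$. From now on, $\nabla$, $\Delta$ and the indices $i,j$ refer to $x$ only.

Let $\Sigma=I\times S$, where $I=[v_0,v_1]$ and $S$ is a flat torus of dimension $n-1$ (a point if $n=1$). For a function $q$ on $\Sigma$ we put
\[
q^\ini=q|_{v=v_0},\qquad (\cJ q)(v)=\int_{v_0}^vq\,dv',
\]
and we write $\|q\|_m$ for the $C^m$ norm.

\begin{definition}[States]
A \emph{state} is a pair $y=(a,e)$. In the YM case, $a=a_i\,dx^i$ with $a_i\in C^\infty(\Sigma,\fg)$, and $e\in C^\infty(S,\fg)$. In the scalar case, $a\in C^\infty(\Sigma,\R)$ and $e$ is absent. States form a Fr\'echet space $\mathcal P$.
\end{definition}

In the YM case let $D_i=\p_i+[a_i,\cdot\,]$, let $F_{ij}$ be the curvature of $a$, and define
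\begin{equation}\label{e:gauss}
E=e+\cJ(D_j\p_va_j),\qquad b=\cJ E.
\end{equation}
The first formula solves the Gauss constraint on $\Sigma$, as in \cite[\S4]{RS}. Set
\[
\cX(a,e)=
\begin{cases}
\cJ\big(\tfrac12D_iE+\tfrac12D_jF_{ji}-[b,\p_va_i]\big)\,dx^i&\text{(YM)},\\[2pt]
\tfrac12\cJ(\Delta a-a^p)&\text{(scalar)}.
\end{cases}
\]
In both cases $\cX$ is a continuous polynomial map, of degree $p$ in $a$. It is local in $x$, and $\cX^\ini=0$.

\begin{definition}[Inputs and trajectories]
An \emph{input} is a smooth function $\kappa(u,x)$ with values in the same space as $a$. A \emph{trajectory} is a smooth solution of
\begin{equation}\label{e:system}
\p_ua=\kappa+\cX(a,e),\qquad \p_ue=-\p_j\kappa_j-[a_j^\ini,\kappa_j].
\end{equation}
\end{definition}

Thus $\kappa=\p_ua^\ini$, and both $a^\ini(u)$ and $e(u)$ are obtained from the input by integration. In the scalar case, \eqref{e:system} is \eqref{e:nlw} for $\phi=a$.

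\begin{proposition}[Dressed equations]\label{p:dress}
A YM trajectory gives the YM solution $A=a_i\,dx^i+b\,du$. Conversely, every smooth YM solution on $\R\times I\times\R^2$ is gauge equivalent to one of this form, with $(a,e)$ solving \eqref{e:system}.
\end{proposition}
\begin{proof}
Parallel transport along $\p_u$ on $\{v=v_0\}$, followed by parallel transport along $\p_v$, gives a gauge with $A_v=0$ and $A_u^\ini=0$. The second step is the dressing of \cite[\S5]{RS}.

In this gauge write $b=A_u$, $E=F_{vu}=\p_vb$ and $e=E^\ini$. Then $F_{vi}=\p_va_i$. Put $Y_\nu=D^\mu F_{\mu\nu}$. The Bianchi identity $D_vF_{ui}=D_uF_{vi}-D_iE$ gives
\begin{gather*}
Y_v=\p_vE-D_j\p_va_j,\qquad Y_i=-2D_u\p_va_i+D_iE+D_jF_{ji},\\
Y_u=-D_uE-D_jF_{uj}.
\end{gather*}
So $Y_v=0$ is \eqref{e:gauss}, $Y_i=0$ is the first equation of \eqref{e:system}, and $Y_u^\ini=0$ is the second. When $Y_v=Y_i=0$, the identity $D^\nu Y_\nu=0$ reads $\p_vY_u=0$. Then $Y_u=0$ follows from $Y_u^\ini=0$.
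\end{proof}

\subsection{Evolution in null time}

\begin{lemma}[Large data, short time]\label{l:short}
Let $(K_m)$ be a sequence of positive numbers. There are constants $C_m$, and $\eps_0\in(0,1)$ depending on the sequence only through $K_3$, with the following property. Let $\lambda\ge1$ and $\delta\lambda^{p-1}\le\eps_0$. Let an initial state $(a^0,e^0)$ and an input on $[0,\delta]$ satisfy
\[
\|a^0\|_m+\|a^\ini(u)\|_m\le K_m\lambda,\qquad \|e(u)\|_m\le K_m\lambda^2
\]
for all $m$ and $u$. Then there is a unique trajectory on $[0,\delta]$, and
\[
\|a(u)\|_m\le C_m\lambda .
\]
For a fixed input, it depends continuously in $C^\infty([0,\delta]\times\Sigma)$ on the initial state.
\end{lemma}
\begin{proof}
See Appendix \ref{a:short}.
\end{proof}

\begin{corollary}[Stability]\label{c:stab}
Fix an input on a compact interval. The initial states that have a trajectory on the whole interval form an open set, and the trajectory depends continuously on them in $C^\infty$.
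\end{corollary}
\begin{proof}
A given trajectory is bounded in $C^3$. Divide the interval into finitely many pieces on which Lemma \ref{l:short} applies, with $\lambda=1$, to all nearby states. The pieces join smoothly, because \eqref{e:system} determines all $u$-derivatives from the state and the input.
\end{proof}

\section{Control by null slabs: first stage}\label{s:first}

\begin{definition}[Controls and cost]
A \emph{control} is an input with compact support in $(0,\delta)\times S$, for some duration $\delta>0$. The \emph{cost} of a trajectory on $[0,\delta]$ is
\[
\int_0^\delta\big(1+\|a(u)\|_0^2\big)\,du .
\]
Let $\sd(y,y')\in[0,\infty]$ be the infimum of the numbers $r$ such that, for every neighbourhood $\cU$ of $y'$, some control steers $y$ into $\cU$ at cost less than $r$.
\end{definition}

\begin{theorem}[Thin slabs]\label{t:slab}
For all states $y,y'\in\mathcal P$ one has $\sd(y,y')=0$.
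\end{theorem}

\begin{remark}[The cost]
The cost bounds the thickness of the slab. Its second term is needed only for the optimal time in Section \ref{s:cubic}, where small waves must cross the slab almost undisturbed.
\end{remark}

\subsection{Proof of Theorem \ref{t:slab}}

\begin{lemma}\label{l:d}
One has $\sd(y,y'')\le\sd(y,y')+\sd(y',y'')$. If $y_l\to y'$, then $\sd(y,y')\le\liminf\sd(y,y_l)$.
\end{lemma}
\begin{proof}
Suppose a control steers $y'$ into an open set $\cU$ at cost less than $r$. By Corollary \ref{c:stab}, it does so for all states in a neighbourhood $\cU'$ of $y'$. Precede it by a control that steers $y$ into $\cU'$. This proves the first claim. The second holds because an open neighbourhood of $y'$ is also a neighbourhood of $y_l$ for large $l$.
\end{proof}

It follows that
\[
\cV=\{\zeta\in\mathcal P:\ \sd(y,y+\tau\zeta)=0\text{ for all }y\in\mathcal P,\ \tau\in\R\}
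\]
is closed under sums, real multiples and limits. We must show that $\cV=\mathcal P$.

\begin{lemma}[Zero modes and memory]\label{l:zero}
$\cV$ contains every pair $(q,e')$ with $q$ independent of $v$.
\end{lemma}
\begin{proof}
Let $\gamma(s,x)$ be smooth, with $\gamma(0)=0$ and $\dot\gamma=\p_s\gamma$ compactly supported in $0<s<1$. Apply the control $\kappa=\delta^{-1}\dot\gamma(u/\delta)$ to $(a^0,e^0)$. The functions $a^\ini(u)$ and $e(u)$ are bounded uniformly in $\delta$, so Lemma \ref{l:short} applies with $\lambda=1$. The cost is $O(\delta)$, and \eqref{e:system} gives, in every $C^m$,
\[
a(\delta)=a^0+\gamma(1)+O(\delta).
\]
This proves the scalar case.

In the YM case, with $D$ the covariant derivative of $(a^0)^\ini$, we also have
\begin{equation}\label{e:memory}
e(\delta)=e^0-D_j\gamma_j(1)-\int_0^1[\gamma_j,\dot\gamma_j]\,ds .
\end{equation}
This is the non-Abelian memory of \cite[\S7.2]{RS}, on the null hypersurface $\{v=v_0\}$.

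Choose $\mu,\nu\in C_c^\infty(0,1)$ with $\int(\mu\dot\nu-\nu\dot\mu)\,ds=-1$. For $P,Q\in\fg$ and $\varphi\in C^\infty(S)$, take
\[
\gamma=\big(\mu(s)\varphi(x)P+\nu(s)Q\big)\,dx^1.
\]
Then $\gamma(1)=0$ and $e(\delta)=e^0+\varphi[P,Q]$. Since $[\fg,\fg]=\fg$, every $(0,e')$ lies in $\cV$.

Next take any $\gamma$ with $\gamma(1)=\tau q$. It shifts $a$ by $\tau q$ and changes $e$ by \eqref{e:memory}. We undo the change in $e$ by the previous step and Lemma \ref{l:d}. Hence $(q,0)\in\cV$.
\end{proof}

Let $\cX^\tp(q)$ be the part of $\cX(q,e)$ that is homogeneous of degree $p$ in $q$. It does not depend on $e$. In the scalar case it is $-\frac12\cJ(q^p)$. In the YM case, with $E_2=\cJ[q_j,\p_vq_j]$,
\begin{equation}\label{e:top}
\cX^\tp(q)_i=\cJ\big(\tfrac12[q_j,[q_j,q_i]]+\tfrac12[q_i,E_2]-[\cJ E_2,\p_vq_i]\big).
\end{equation}

\begin{lemma}[New directions]\label{l:new}
If $(q,0)\in\cV$, then $(\cX^\tp(q),0)\in\cV$.
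\end{lemma}
\begin{proof}
Fix $y=(a^0,e^0)$ and $\tau>0$. Evolve $y+(\lambda q,0)$ with zero input for the time $\delta=\tau\lambda^{-p}$. Then $a^\ini$ and $e$ are constant, and $\delta\lambda^{p-1}\to0$ as $\lambda\to\infty$.

By Lemma \ref{l:short}, $a=O(\lambda)$ in every $C^m$, uniformly in $u$. Therefore $\p_ua=O(\lambda^p)$, and so $a=\lambda q+O(1)$. Inserting this in the equation gives $\p_ua=\lambda^p\cX^\tp(q)+O(\lambda^{p-1})$. The final state is thus $y_\lambda+(\lambda q,0)$, where
\[
y_\lambda\to y+\tau(\cX^\tp(q),0)\qquad\text{as }\lambda\to\infty .
\]
The cost of this trajectory is $O(\lambda^{2-p})$. Since $(q,0)\in\cV$, the triangle inequality through $y+(\lambda q,0)$ and $y_\lambda+(\lambda q,0)$ gives $\sd(y,y_\lambda)=O(\lambda^{2-p})$. By Lemma \ref{l:d},
\[
\sd\big(y,y+\tau(\cX^\tp(q),0)\big)=0.
\]
Since $p$ is odd, replacing $q$ by $-q$ gives the same for $\tau<0$.
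\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slab}]
We write $q\in\cV$ for $(q,0)\in\cV$. If $q_0,q\in\cV$, then $s\mapsto\cX^\tp(q_0+sq)$ is a polynomial with values in the linear space $\cV$. Its coefficient of $s$ therefore lies in $\cV$.

In the scalar case take $q_0=1$. This shows that $q\in\cV$ implies $\cJ q\in\cV$.

In the YM case take $q_0=Q\,dx^2$ with $Q\in\fg$ constant, and $q=\psi\,dx^1\in\cV$. Then $E_2=O(s^2)$, and by \eqref{e:top} the coefficient of $s$ is $\frac12[Q,[Q,\cJ\psi]]\,dx^1$. Sum over a basis $(Q_\beta)$ of $\fg$, orthonormal for an invariant inner product. This gives
\[
\mathsf C\cJ\psi\,dx^1\in\cV,\qquad \mathsf C=\sum_\beta\mathrm{ad}_{Q_\beta}^2 .
\]
The operator $\mathsf C$ is negative definite, since $\fg$ has no centre. The same argument applies with $dx^1$ and $dx^2$ exchanged.

In both cases, Lemma \ref{l:zero} and induction on the degree show that $\cV$ contains every $q$ that is polynomial in $v$ with smooth coefficients on $S$. Such $q$ are dense. Since $\cV$ is closed and contains all $(0,e')$, it equals $\mathcal P$.
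\end{proof}

\subsection{Sweeping the ball}

\begin{proposition}\label{p:sweep}
Let $T>2R$, $m\in\mathbb N$ and $\eps>0$. For every smooth datum on $\overline\Omega$ there is a smooth solution on $Z_T$ which induces it at $t=0$, and whose datum at $t=T$ has $C^m$ norm less than $\eps$. In the YM case, the datum at $t=0$ is attained up to a smooth gauge transformation.
\end{proposition}
\begin{proof}
On $Z_T$ we have $u\le R$ at $t=0$, and $T-R\le u\le T+R$ at $t=T$. Fix $u_0\in(R,T-R)$. Choose $I$ to contain the range of $v$ on $Z_T$, and let $S$ have periods larger than $2R+4$.

Take the global solution of Lemma \ref{l:ext}, in the gauge of Proposition \ref{p:dress}. Multiply its state at $u_0$ and its input by a cut-off in $x$, equal to $1$ for $|x|\le R+1$ and supported in $|x|<R+2$. We regard the results as functions on $\Sigma$ and $S$. Start a trajectory from this state, with this input near $u_0$, and switch the input off smoothly in a short time. Lemma \ref{l:short} provides the trajectory.

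The system \eqref{e:system} is local in $x$. So over $|x|<R+1$ this trajectory has the same $u$-derivatives at $u_0$ as the global solution, and the two join smoothly.

The zero state with zero input is a trajectory. By Corollary \ref{c:stab}, there is a neighbourhood $\cU$ of $0$ whose states have zero-input trajectories of duration $T+R$, as small in $C^\infty$ as we wish. By Theorem \ref{t:slab}, we can steer into $\cU$ before $u=T-R$. Continue with zero input and restrict to $Z_T$.
\end{proof}

\section{Exact control of Yang--Mills fields: second stage}\label{s:YM}

\begin{theorem}[Yang--Mills]\label{t:YM}
Let $T>8R$ and $k\ge2$. For any two smooth YM data on $\overline\Omega$ there is a $C^k$ solution of the Yang--Mills equations on $Z_T$ that induces the first at $t=0$ and the second at $t=T$.
\end{theorem}

\subsection{Small data}

\begin{lemma}\label{l:YMsmall}
Let $T>2R$ and $s\ge3$. Every YM datum that is small enough in $H^{s+1}(\Omega)\times H^s(\Omega)$ is the initial datum of a $C^{s-2}$ solution on $Z_T$, in temporal gauge, with $\bE=\bB=0$ at $t=T$.
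\end{lemma}
\begin{proof}
The system \eqref{e:temporal} for $(\bA,\bE,\bB)$ is symmetric hyperbolic, with constant principal part and a quadratic nonlinearity. For small data in $H^s(\R^3)$ it has a solution on $[0,T]$, which depends smoothly on the data and is $C^{s-2}$.

If $\bB$ is the magnetic field of $\bA$ initially, it remains so. In that case
\[
\p_t\Div_\bA\bE=[\bE_l,\bE_l]-[\bB_l,\bB_l]=0
\]
at every point. So the Gauss constraint holds on $Z_T$ as soon as it holds on $\Omega$ at $t=0$. We need not impose it outside $\Omega$.

Extend the given datum to $\R^3$ by a bounded linear operator. Add a pair $(\bA',\bE')\in H^{s+1}\times H^s$ vanishing on $\Omega$, and solve \eqref{e:temporal}. Let $\mathcal Q:H^{s-1}(\Omega)\to H^s(\Omega)$ be the right inverse of the divergence given by the Dirichlet problem. Then $\Pi=1-\mathcal Q\Div$ projects $H^s(\Omega)$ onto the space $\mathcal D$ of divergence-free fields. We first solve
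\begin{equation}\label{e:proj}
\Pi\bE(T)=\Pi\bB(T)=0
\end{equation}
for $(\bA',\bE')$. By the implicit function theorem, it suffices to show that the derivative in $(\bA',\bE')$ at zero maps onto $\mathcal D\times\mathcal D$. This derivative is given by Maxwell's equations with initial fields $(\bE',\curl\bA')$.

Every element of $\mathcal D$ is the curl of a field in $H^{s+1}(\Omega)$ \cite{CM}. So a target in $\mathcal D\times\mathcal D$ is the restriction of $(\curl Z_1,\curl Z_2)$, with $Z_1,Z_2\in H^{s+1}(\R^3)$ supported in $|\x|\le R+\eta$ and $\eta<T-2R$. Let $(\tilde\bE,\tilde\bB)$ be the Maxwell field with these values at time $T$. Let $Y$ solve
\[
\Box Y=0,\qquad Y[T]=(Z_2,\curl Z_1).
\]
The components of $\tilde\bE$ and $\tilde\bB$ solve the wave equation, and comparing data at $T$ gives $\tilde\bB=\curl Y$. By Huygens' principle, $(\bA',\bE')=(Y(0),\tilde\bE(0))$ vanishes on $\Omega$. It is the required preimage.

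Hence \eqref{e:proj} has a solution, which tends to zero with the given datum. On $\Omega$ at time $T$, the Gauss constraint now gives
\[
\bE=\mathcal Q\Div\bE=-\mathcal Q[\bA_l,\bE_l].
\]
Since $\bA$ is small in $H^s$, this forces $\bE=0$. The Bianchi identity $\Div_\bA\bB=0$ gives $\bB=0$ in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{t:YM}}
Let $T'=T/4>2R$ and $s=k+2$. Apply Proposition \ref{p:sweep} to the first datum, so that at time $T'$ it is small enough for Lemma \ref{l:YMsmall}. Put this solution in temporal gauge by a transformation equal to $1$ at $t=T'$. Continue it up to $t=2T'$ by Lemma \ref{l:YMsmall}. In temporal gauge the equations determine the time derivatives from the Cauchy data, so the two pieces form a $C^k$ solution.

At $t=2T'$ the connection $\bA$ is flat on the ball. A time-independent gauge transformation of class $C^{k+1}$ therefore makes the datum at $t=2T'$ zero. Do the same backwards in time from the second datum. The two solutions join at $t=T/2$ to a $C^k$ solution on $Z_T$.

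Its data at $t=0$ and $t=T$ differ from the prescribed ones by $C^{k+1}$ gauge transformations on $\overline\Omega$. Since $\overline\Omega$ is contractible and $G$ is connected, these are the two end values of a $C^{k+1}$ map $Z_T\to G$. Undoing this transformation proves the theorem.\qed

\section{Exact control of defocusing waves: second stage}\label{s:nlw}

\begin{theorem}[Defocusing waves]\label{t:nlw}
Let $T>12R$, or let $p=3$ and $T>2R$. For all $y^0,y^1\in\cH_\Omega$ there is a solution
\[
\phi\in C([0,T];H^1(\Omega))\cap C^1([0,T];L^2(\Omega))\cap L^p([0,T];L^{2p}(\Omega))
\]
of \eqref{e:nlw} with $\phi[0]=y^0$ and $\phi[T]=y^1$.
\end{theorem}

\begin{remark}[Optimality]
If $T<2R$, the point $(T/2,0)$ lies in the interior of the domains of dependence of both $\{0\}\times\Omega$ and $\{T\}\times\Omega$. So the datum of a spatially constant solution that is nonzero at time $T/2$ cannot be steered to zero.
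\end{remark}

\begin{corollary}[Control by a force]\label{c:internal}
Let $T$ be as in Theorem \ref{t:nlw}. Any two data in $\cH$ are joined by a solution of $\Box\phi+\phi^p=g$ on $[0,T]\times\R^n$, with $g\in L^1_tL^2$ vanishing on $\Omega$.
\end{corollary}
\begin{proof}
Take the solution $\phi_1$ of Theorem \ref{t:nlw} on a slightly larger ball. Let $\beta$ be a cut-off supported in that ball and equal to $1$ on $\Omega$. Let $\phi_2$ interpolate, by a cut-off in time, between the free waves with the two prescribed data. Then $\phi=\beta\phi_1+(1-\beta)\phi_2$ has the required properties, by \eqref{e:stri}.
\end{proof}

\subsection{The linear problem}
Let $T>2R$. Let $\mathcal C$ be the Hilbert space of pairs $(z,g)\in\cH\times L^2([0,T]\times\R^n)$ supported in $R\le|\x|\le R+T+1$. For $V\in L^{p'}_tL^{2p'}$ define
\[
\cL_V(z,g)=w[T]\big|_\Omega,\qquad\text{where}\quad(\Box+V)w=g,\quad w[0]=z .
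\]

\begin{lemma}\label{l:linear}\leavevmode
\begin{enumerate}
\item The range of $z\mapsto\cL_V(z,0)$ is closed and has finite codimension in $\cH_\Omega$.
\item Suppose also that $V\in L^\infty_tL^3$, and that $V$ vanishes for $u_0<u<u_1$, where $R<u_0<u_1<T-R$. If $n=1$, suppose that $V$ is bounded. Then $\cL_V$ is onto.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $U(t)$ be the free wave group, and take $2R+2\eta<T$. Let $\beta$ be a cut-off equal to $1$ on $\Omega$ and supported in $|\x|\le R+\eta$. The fundamental solution is smooth off the light cone, so $\beta U(-T)\mathcal E$ is compact. For $z=(1-\beta)U(-T)\mathcal Ey$ we therefore have $\cL_0(z,0)=y+\mathcal Ky$, with $\mathcal K$ compact.

The difference $\cL_V-\cL_0$ is the Duhamel integral of $-Vw$. Multiplication by $V$, from the space on the left of \eqref{e:stri} to $L^1_tL^2$, has norm at most $\|V\|_{L^{p'}_tL^{2p'}}$. It is compact for $V\in C_c^\infty$ by Rellich's theorem, and hence for all $V$ by density. So the range contains that of the identity plus a compact operator.

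(2) By (1), the range of $\cL_V$ is closed. A functional that annihilates it has the form
\[
w[T]\mapsto\langle\psi_0,\p_tw(T)\rangle-\langle\psi_1,w(T)\rangle,
\]
with $(\psi_0,\psi_1)\in L^2\times H^{-1}$ supported in $\overline\Omega$. Solve $(\Box+V)\psi=0$ with $\psi[T]=(\psi_0,\psi_1)$. This problem is well posed in $L^2\times H^{-1}$, because $V$ maps $L^2$ to $H^{-1}$. The value of the functional on $\cL_V(0,g)$ is $\int g\psi$. With finite speed of propagation, this shows that $\psi=0$ for $|\x|>R$.

If $n=1$, exchange the roles of time and space. Sideways uniqueness shows that $\psi$ vanishes near $\{t=T/2\}$, since $T/2>R$. So $\psi=0$.

Let $n\ge2$. In the slab $u_0<u<u_1$ we have $2\p_u\p_v\psi=\Delta\psi$, and the support of $\psi$ is bounded and stays away from $t=0$ and $t=T$. The moments $M_m=\int v^m\psi\,dv$ have compact support in $x$ and satisfy
\[
\Delta M_0=0,\qquad\Delta M_m=-2m\,\p_uM_{m-1}.
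\]
By induction they all vanish, so $\psi=0$ in the slab. The part of $\psi$ lying after the slab is then itself a solution. It vanishes near $t=0$ and equals $\psi$ near $t=T$. Hence $(\psi_0,\psi_1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:nlw} for $T>12R$}
Let $T'=T/6>2R$. By time reversal it suffices to steer $y^0$ to zero in time $3T'$. We use three steps of duration $T'$. Solutions with matching Cauchy data concatenate in the stated class.

\emph{Step 1: reaching a smooth datum.} For $(z,0)\in\mathcal C$, let $\mathcal F(z)\in\cH_\Omega$ be the datum at time $T'$ of the solution with initial datum $\mathcal Ey^0+z$. The map $\mathcal F$ is smooth. Its derivative at zero is $\cL_V(\cdot,0)$, with $V=p\phi^{p-1}$ and $\phi$ the solution for $z=0$.

By Lemma \ref{l:linear}(1) and density, the range of this derivative has a finite-dimensional complement $\mathcal S$ consisting of smooth data on $\overline\Omega$. The map $(z,\sigma)\mapsto\mathcal F(z)+\sigma$, with $\sigma\in\mathcal S$, is a submersion at zero. Its image contains an open set, and hence a smooth datum. So $\mathcal F(z)$ is smooth for some $z$.

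\emph{Step 2: reaching a small datum.} Apply Proposition \ref{p:sweep}.

\emph{Step 3: reaching zero.} For small $y\in\cH_\Omega$ and small $(z,g)\in\mathcal C$, solve $\Box\phi+\phi^p=g$ with datum $\mathcal Ey+z$. At zero, the derivative of $\phi[T']|_\Omega$ with respect to $(z,g)$ is $\cL_0$, which is onto by Lemma \ref{l:linear}(2). The implicit function theorem gives $(z,g)$ with $\phi[T']|_\Omega=0$.\qed

\subsection{Proof of Theorem \ref{t:nlw} for $p=3$ and $T>2R$}\label{s:cubic}
There is now no time for separate steps, and the correction has to travel through the slabs. Fix
\[
R<u_0<u_1<u_2<T-R .
\]
Let $\phi^-$ and $\phi^+$ be the global solutions with $\phi^-[0]=\mathcal Ey^0$ and $\phi^+[T]=\mathcal Ey^1$. Let $\chi$ be the indicator function of $\Omega$, and put
\[
\phi_*=\begin{cases}\phi^-&u<u_0,\\0&u_0<u<u_1,\\\phi^+&u>u_1,\end{cases}
\qquad V=3\chi\phi_*^2 .
\]
We write $L^q_uL^r$ for mixed norms whose inner norm is taken on the null slice $\Sigma_u=\{u=\text{const},\ 0\le t\le T\}$. The energy flux through $\Sigma_u$ controls all derivatives tangent to it. Hence
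\begin{equation}\label{e:flux}
\|w\|_{L^\infty_uL^6}\le C\big(\|w[0]\|_\cH+\|\Box w\|_{L^1_tL^2}\big).
\end{equation}
In particular $V\in L^\infty_tL^3\cap L^\infty_uL^3$, and $V$ is bounded if $n=1$. By Lemma \ref{l:linear}(2), $\cL_V$ has a bounded right inverse $\mathcal R$. Below, constants may depend on $\phi_*$ but never on $\eps$.

\begin{lemma}[Reference solutions]\label{l:ref}
For every $\eps\in(0,1)$ there are a Lipschitz, piecewise smooth solution $\bar\phi$ of \eqref{e:nlw} on $Z_T$ and a union $J\subset[u_0,u_2]$ of two intervals such that
\begin{enumerate}
\item $\|\bar\phi[0]-y^0\|_{\cH_\Omega}+\|\bar\phi[T]-y^1\|_{\cH_\Omega}\le\eps$;
\item $\|\bar\phi-\phi_*\|_{L^6(\Sigma_u\cap Z_T)}\le\eps$ for almost every $u\notin J$;
\item $\int_J\big(1+\|\bar\phi\|^2_{L^\infty(\Sigma_u\cap Z_T)}\big)\,du\le\eps^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Approximate the data of $\phi^\pm$ by data in $C^\infty_c$. By continuous dependence and \eqref{e:flux}, the resulting smooth solutions $\tilde\phi^\pm$ are close to $\phi^\pm$ in energy and in $L^\infty_uL^6$. Choose $I$ to contain the range of $v$ on $Z_T$. For a large enough torus $S$, both $\tilde\phi^\pm$ are trajectories on $[-R,T+R]$, since they have bounded support in $x$ there.

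Follow $\tilde\phi^-$ up to $u_0$. By Theorem \ref{t:slab}, steer at small cost to a state so close to zero that its zero-input trajectory stays small until $u_1$. At $u_1$, steer at small cost, in some time $\delta$, to a state close to that of $\tilde\phi^+$ at $u_1$. Then use the input of $\tilde\phi^+$, delayed by $\delta$. By Corollary \ref{c:stab}, the trajectory stays $C^1$-close to $\tilde\phi^+(u-\delta,\cdot)$, and therefore to $\tilde\phi^+$.

Let $J$ be the union of the two steering intervals. At the junctions, $\bar\phi$ and its derivatives in $(v,x)$ are continuous. Since $\Box=2\p_u\p_v-\Delta$, the equation holds weakly across them.
\end{proof}

In the slabs $\bar\phi$ is large, and the usual energy estimate for a perturbation is not uniform in $\eps$. We use an estimate that gives up control of $\p_u w$ there. Let $h(u)=\max(u-u_2,0)$, and define
\begin{align*}
\|w\|_*&=\|w\|_{L^\infty_uL^2}+\|w\|_{L^3_uL^6}+\|h^{1/6}w\|_{L^6},\\
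\|F\|_\cY&=\|F\|_{L^1_uL^2}+\|h^{1/2}F\|_{L^2}.
\end{align*}
Norms without a subscript $u$ or $t$ are taken over $[0,T]\times\R^n$.

\begin{lemma}[Degenerate energy estimate]\label{l:weak}
Let $w$ be a finite-energy solution of $(\Box+V)w=F\in L^2$, with $w[0]$ and $F$ supported in $|\x|\le R+T+1$. Then
\[
\|w\|_*+\|w[T]\|_{\cH_\Omega}\le C\big(\|w[0]\|_\cH+\|F\|_\cY\big).
\]
\end{lemma}
\begin{proof}
See Appendix \ref{a:weak}.
\end{proof}

Now set
\[
\cN(w)=\chi\big((\bar\phi+w)^3-\bar\phi^3\big)-Vw=\chi\big(3(\bar\phi^2-\phi_*^2)w+3\bar\phi w^2+w^3\big).
\]
We claim that, for $\|w\|_*,\|w'\|_*\le1$,
\begin{equation}\label{e:N}
\|\cN(w)-\cN(w')\|_\cY\le C\big(\eps+\|w\|_*+\|w'\|_*\big)\|w-w'\|_* .
\end{equation}
H\"older's inequality gives $\|w_1w_2w_3\|_\cY\le C\|w_1\|_*\|w_2\|_*\|w_3\|_*$. This handles the term $w^3$. By Lemma \ref{l:ref}(2), it also handles all terms for $u\notin J$.

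For $u\in J$ we have $h=0$. With all norms restricted to $\{u\in J\}$, Lemma \ref{l:ref}(3) gives
\begin{align*}
\|\chi\phi_*^2w\|_{L^1_uL^2}&\le C|J|^{2/3}\|w\|_{L^3_uL^6}\le C\eps\|w\|_*,\\
\|\chi\bar\phi^2w\|_{L^1_uL^2}&\le\eps^2\|w\|_{L^\infty_uL^2},\\
\|\chi\bar\phi w_1w_2\|_{L^1_uL^2}&\le\eps\|w_1\|_{L^4}\|w_2\|_{L^4}.
\end{align*}
Finally, $\|w\|_{L^4}^4\le\|w\|_{L^\infty_uL^2}\|w\|^3_{L^3_uL^6}\le\|w\|_*^4$. This proves \eqref{e:N}.

Let $w^0=\mathcal E(y^0-\bar\phi[0])$. For $\xi\in\cH_\Omega$ put $(z,g)=\mathcal R\xi$, and let $w_\xi$ solve
\begin{equation}\label{e:w}
(\Box+V)w+\cN(w)=g,\qquad w[0]=w^0+z .
\end{equation}
This problem has a finite-energy solution on $[0,T]$, depending continuously on $w[0]$ and $g$. Indeed, the nonlinearity is locally Lipschitz from $H^1$ to $L^2$. Since $\bar\phi$ is bounded, Gronwall's lemma controls
\[
\int\big(\tfrac12|\p_{t,\x}w|^2+\tfrac12w^2+\tfrac14\chi w^4\big)\,d\x .
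\]
This bound depends on $\eps$, and we use it only for existence and continuity.

Let $\eps,\|\xi\|\le r$, where $r$ is small and independent of $\eps$. Multiply $w[0]$ and $g$ in \eqref{e:w} by a parameter in $[0,1]$. By Lemma \ref{l:weak}, the norm $\|w\|_*$ is continuous in this parameter. A continuity argument, using Lemma \ref{l:weak} and \eqref{e:N}, then gives
\[
\|w_\xi\|_*\le C(\eps+\|\xi\|).
\]
The same two estimates, applied to a difference, give $\|w_\xi-w_{\xi'}\|_*\le C\|\xi-\xi'\|$.

Write $w_\xi[T]|_\Omega=\xi+\rho(\xi)$. Since $\cL_V\mathcal R\xi=\xi$, the term $\rho(\xi)$ is the final datum on $\Omega$ of the solution of
\[
(\Box+V)\tilde w=-\cN(w_\xi),\qquad\tilde w[0]=w^0 .
\]
Lemma \ref{l:weak} and \eqref{e:N} give $\|\rho(0)\|\le C\eps$ and $\|\rho(\xi)-\rho(\xi')\|\le Cr\|\xi-\xi'\|$. Fix $r$ with $Cr\le\frac12$, and then take $\eps$ small. By the contraction principle there is $\xi$ with $\|\xi\|\le r$ and
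\[
\xi+\rho(\xi)=y^1-\bar\phi[T].
\]
Since $z$ and $g$ vanish on $\Omega$, the function $\phi=\bar\phi+w_\xi$ solves \eqref{e:nlw} on $Z_T$ and joins $y^0$ to $y^1$.\qed

\appendix
\section{Proofs of some lemmas}\label{a:proofs}

\subsection{Proof of Lemma \ref{l:short}}\label{a:short}
Put $\alpha=\p_va$. Put $\omega=\nabla a$ in the scalar case and $\omega=(E,F_{12})$ in the YM case. The equations take the form
\begin{equation}\label{e:first}
2\p_u\alpha+M^*\omega=N_1,\qquad\p_v\omega-M\alpha=N_2,\qquad a=a^\ini+\cJ\alpha,
\end{equation}
with $\alpha|_{u=0}$, $\omega^\ini$ and $a^\ini$ given. Here $M^*$ is the formal adjoint of $M$ on $S$.

In the scalar case $M=\nabla$, $N_1=-a^p$ and $N_2=0$. In the YM case
\[
M\alpha=(\p_1\alpha_1+\p_2\alpha_2,\ \p_1\alpha_2-\p_2\alpha_1).
\]
The term $N_1$ is then a sum of brackets $[a,\omega]$ and $[\cJ E,\alpha]$, and $N_2$ is a sum of brackets $[a,\alpha]$. Conversely, a solution of \eqref{e:first} solves \eqref{e:system}, because $\omega$ and its expression in terms of $(a,e)$ have the same value at $v_0$ and the same $v$-derivative.

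\emph{The linear problem.} Let $H=H^2(S)$, which is an algebra. For given $N_1$ and $N_2$,
\[
\p_u\|\alpha\|_H^2+\tfrac12\p_v\|\omega\|_H^2=\langle N_1,\alpha\rangle_H+\langle N_2,\omega\rangle_H .
\]
Let $X=C_uL^2_vH\times C_vL^2_uH$. Integration over rectangles in $(u,v)$ gives
\[
\|(\alpha,\omega)\|_X\le C\big(\|\alpha|_{u=0}\|_{L^2_vH}+\|\omega^\ini\|_{L^2_uH}+\|N_1\|_{L^1_uL^2_vH}+\|N_2\|_{L^1_vL^2_uH}\big),
\]
with $C$ independent of $\delta$. For each Fourier mode on $S$ the linear problem is a Volterra system, and so is solvable. By density, the estimate defines a bounded solution operator.

\emph{The fixed point.} Let $\ell=\|(\alpha,\omega)\|_X+\|a^\ini\|_{C_uH}$. Then
\[
\sup_{u,v}\|a\|_H\le C\ell,\qquad\|\cJ E\|_{L^2_uL^\infty_vH}\le C\ell .
\]
By the Cauchy--Schwarz inequality in $u$, the YM sources are bounded by $C\delta^{1/2}\ell^2$ in the norms above. The scalar source is bounded by $C\delta\ell^p$. The same bounds hold for the associated multilinear maps.

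Divide the unknowns and the data by $\lambda$. The data are then bounded in terms of $K_3$; for $\omega^\ini$ we use $\delta^{1/2}\lambda^2\le\lambda$. The nonlinear terms become multilinear maps of norm at most $C\eps_0^{1/2}$. For small $\eps_0$, the contraction principle gives a solution with $\|(\alpha,\omega)\|_X\le C\lambda$, depending smoothly on the data. The same estimate on short subintervals gives uniqueness.

\emph{Derivatives in $x$.} The fixed point equation commutes with translations of $S$. The rescaled data depend smoothly on the translation, with derivatives bounded in terms of $(K_m)$. By the implicit function theorem, so does the rescaled solution. Hence $\alpha=O(\lambda)$ in $C_uL^2_vH^k(S)$ for every $k$.

\emph{Derivatives in $v$.} Suppose that $\alpha=O(\lambda)$ in $C_uH^m_vH^k(S)$ for every $k$. Integrating in $v$ gives $a=O(\lambda)$ and $\omega,b=O(\lambda^2)$ in $C_uH^{m+1}_vH^k(S)$ for every $k$. The first equation of \eqref{e:first} reads
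\[
\p_u\alpha+[b,\alpha]=O(\lambda^p)
\]
in these spaces, with $b=0$ in the scalar case. It is a linear ordinary differential equation in the algebra $H^{m+1}_vH^k(S)$. Since $\delta\lambda^2\le1$ and $\delta\lambda^p\le\lambda$, it gives $\alpha=O(\lambda)$ there. By induction, $\|a(u)\|_m\le C_m\lambda$ for all $m$.

Smoothness in $u$ now follows from \eqref{e:system}. For a fixed input, a convergent sequence of initial states gives trajectories that are bounded in $C^\infty$ and convergent in $X$. They therefore converge in $C^\infty$.\qed

\subsection{Proof of Lemma \ref{l:weak}}\label{a:weak}
Let $K=\|w[0]\|_\cH+\|F\|_\cY$. All functions are supported in a fixed bounded set, so $\|F\|_\cY\le C\|F\|_{L^2}$. First let $V=0$. By density we may take $w$ smooth. Up to divergences in $x$,
\begin{align}
\p_u(w_v^2)+\tfrac12\p_v|\nabla w|^2&=Fw_v,\label{e:id1}\\
\tfrac12\p_u(h|\nabla w|^2)+\p_v(hw_u^2)&=hFw_u+\tfrac12h'|\nabla w|^2.\label{e:id2}
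\end{align}
Both currents have nonnegative flux through the level sets of $u$, $v$ and $t$. We integrate over the parts of $\{0\le t\le T\}$ where $u\le u^*$ or where $v\le v^*$.

The right side of \eqref{e:id1} contributes at most $K\|w_v\|_{L^\infty_uL^2}$, which can be absorbed. Hence
\[
\|w_v\|_{L^\infty_uL^2}+\|\nabla w\|_{L^\infty_vL^2}+\|(w_v,\nabla w)|_{t=T}\|_{L^2}\le CK .
\]
In particular $\|\nabla w\|_{L^2}\le CK$, which bounds the last term of \eqref{e:id2}. The other term on its right contributes at most $CK\|h^{1/2}w_u\|_{L^\infty_vL^2}$. Hence
\[
\|h^{1/2}\nabla w\|_{L^\infty_uL^2}+\|h^{1/2}w_u|_{t=T}\|_{L^2}\le CK .
\]
Integrating $w_v$ along the generators from $t=0$, and using the trace theorem there, gives
\[
\|w\|_{L^\infty_uL^2}+\|w(T)\|_{L^2}\le CK.
\]
On $\{T\}\times\Omega$ we have $h\ge T-R-u_2>0$. So $\|w[T]\|_{\cH_\Omega}\le CK$.

On $\R^3$, Sobolev's inequality and separate scalings of the three variables give $\|f\|_{L^6}^3\le C\prod_l\|\p_lf\|_{L^2}$. Apply this on $\Sigma_u$, after extending $w$ in $v$ by reflection and a cut-off. If $n<3$, first multiply by a fixed bump function of the missing variables. With $\mu(u)=\|\nabla w\|_{L^2(\Sigma_u)}$, we obtain
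\[
\|w\|^3_{L^6(\Sigma_u)}\le CK\big(K^2+\mu(u)^2\big).
\]
We have shown that $\int\mu^2\,du\le CK^2$ and $h\mu^2\le CK^2$. These give $\|w\|_{L^3_uL^6}\le CK$ and $\|h^{1/6}w\|_{L^6}\le CK$. This proves the lemma for $V=0$.

For general $V$ write $w=w_1+w_2$, where $\Box w_1=F$ and $w_1[0]=w[0]$. Then $(\Box+V)w_2=-Vw_1$ with zero data, and
\[
\|Vw_1\|_{L^2}\le\|V\|_{L^\infty_uL^3}\|w_1\|_{L^2_uL^6}\le CK .
\]
Since $V\in L^\infty_tL^3$, the usual energy estimate gives $\sup_t\|w_2[t]\|_\cH\le CK$. Hence $\|\Box w_2\|_{L^2}\le CK$, and the case $V=0$ applies to $w_2$.\qed

\end{document}
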